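\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\iprod}[1]{\langle#1\rangle}

\title{Learning Arbitrary Gaussian Mixtures in Singly Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
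\maketitle
\thispagestyle{empty}

\begin{abstract}
Learning a mixture of $k$ Gaussians in $d$ dimensions, with no assumption on its weights, means or covariances, is a basic problem in statistics. It has been solvable in polynomial time for fixed $k$ since 2010, but the known running times are doubly exponential in $k$. We give an algorithm that learns any such mixture to total variation distance $\eps$ in time $2^{\poly(k)}(d/\eps)^{O(k)}$. It outputs a mixture of at most $k$ Gaussians, and the exponent of $d$ matches the statistical query lower bound up to a constant factor. The same time suffices to recover the parameters when the weights and the pairwise distances between components are at least $\eps$. The algorithm list-decodes each component from one-dimensional projections, using resilience, anti-concentration, and conditioning on a single inlier. Its main ingredient is a resilience theorem for univariate mixtures with exponent $O(k)$ that needs neither separation nor bounds on the parameters.
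\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Introduction}

Data that pools several populations is commonly modeled as a mixture, and the most studied case is the Gaussian one. Samples are drawn independently from
\[
M=\sum_{j=1}^k w_j\,\cN(\mu_j,\Sigma_j)
\]
on $\R^d$. We assume only that the covariances are positive definite. Components may overlap, may have tiny weight, and may be arbitrarily ill conditioned. We call $M$ a \emph{$k$-mixture}, allowing fewer than $k$ components. The goal is to find a $k$-mixture within total variation distance $\eps$ of $M$ and, when the components are distinguishable, to find the components themselves.

For the first goal, $\tilde O(kd^2/\eps^2)$ samples suffice if running time is ignored \cite{ABH20}. Moitra and Valiant \cite{MV10} and Belkin and Sinha \cite{BS10} gave polynomial time algorithms for fixed $k$. The known bounds on the degree of the polynomial grow at least exponentially with $k$, so the running time is doubly exponential in $k$; see the discussion in \cite{CKS24}. On the other side, the statistical query lower bound is $d^{\Omega(k)}$ \cite{DKS17}. To our knowledge it has remained open whether time $(d/\eps)^{\poly(k)}$ is achievable.

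From the point of view of one component, all the others are outliers, and they may be the majority. This suggests list decoding. Raghavendra and Yau \cite{RY20} organize list decoding around two steps. First, anti-concentration makes the inliers \emph{resilient}: any parameter that fits a small share of them is close to the truth. Second, \emph{conditioning} on one observation being an inlier singles out a candidate, and varying that observation produces a list. Applied directly to the samples, algorithms of this kind take time $d^{\poly(1/\alpha)}$ for inlier fraction $\alpha$, and here $\alpha$ can be as small as $\eps/k$. We work with the means and variances of one-dimensional projections instead, and view the passage from one dimension to $d$ dimensions as list decodable regression, with a decoder that resembles these two steps. There, one observation in $k$ is an inlier whatever the weights are.

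\paragraph{Results.}
Our main result is an algorithm whose exponent is linear in $k$.

\begin{theorem}\label{thm:main}
There is an algorithm that, given $k$, $\eps\in(0,1/2)$ and samples from an arbitrary $k$-mixture $M$ on $\R^d$, uses
\[
2^{\poly(k)}\,(d/\eps)^{O(k)}
\]
samples and time, and with probability at least $0.9$ outputs a $k$-mixture $\hat M$ with $\dtv(M,\hat M)\le\eps$.
\end{theorem}

The same bound holds for parameter recovery under the minimal conditions of \cite{MV10}.

\begin{theorem}\label{thm:param}
Suppose that the components $g_j=\cN(\mu_j,\Sigma_j)$ of $M$ have weights $w_j\ge\eps$ and satisfy $\dtv(g_i,g_j)\ge\eps$ for $i\ne j$. There is an algorithm that uses $2^{\poly(k)}(d/\eps)^{O(k)}$ samples and time, and with probability at least $0.9$ outputs numbers $\hat w_j$ and Gaussians $\hat g_j$ such that, after relabeling, $|\hat w_j-w_j|\le\eps$ and $\dtv(\hat g_j,g_j)\le\eps$ for all $j$.
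\end{theorem}

Time is counted in the real RAM model, with unit cost for arithmetic, comparisons, square roots, exponentials, and drawing a uniform or standard normal variable. The bounds do not depend on the size of the means or on the condition numbers of the covariances.

The exponent of $d$ is optimal up to a constant factor among statistical query algorithms \cite{DKS17}. For parameter recovery, the exponent of the inverse accuracy must grow linearly in $k$ even when $d=1$ \cite{HP15}. We do not know whether the exponent of $1/\eps$ in Theorem~\ref{thm:main} can be made independent of $k$. We have not optimized the factor $2^{\poly(k)}$, and our algorithm does not tolerate corrupted samples.

Three things keep exponents from multiplying. First, two univariate $k$-mixtures at distance $2^{-\poly(k)}\eta^{O(k)}$ have the same components up to error $\eta$, however those components cluster (Theorem~\ref{thm:resilience}). Second, list decoding passes from one dimension to $d$ dimensions with only a $\poly(d,k)$ loss of accuracy (Theorem~\ref{thm:lift}). Third, we use clustering only to choose coordinates. Every estimate is computed from unfiltered samples of $M$, so clustering errors never enter it (Theorem~\ref{thm:list}).

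\subsection{Related Work}

\paragraph{Gaussian Mixtures.}
The closest works are those of Kalai, Moitra and Valiant \cite{KMV10} and Moitra and Valiant \cite{MV10}. We take their plan of solving univariate problems along many directions and recursing on directions in which a component is thin. We also use their bound on the sign changes of a combination of Gaussians. Their running time is $(d/\eps)^{f(k)}$, with $f$ at least exponential. Bakshi et al.\ \cite{BDJ22} reduced the dependence on the dimension to $d^{O(k)}$ and tolerate corruptions, but their exponent of $1/\eps$ is still at least exponential in $k$. Liu and Moitra \cite{LM21} gave another robust algorithm for fixed $k$.

Singly exponential or better bounds were known under further assumptions. Chen, Kontonis and Shah \cite{CKS24} construct a sampler in time $d^{\poly(k/\eps)}$ when the parameters are bounded and the covariances are well conditioned. Ivkov and Kothari \cite{IK22} cluster well separated mixtures in time $d^{\poly(1/w_{\min})}$. Spherical and location mixtures are much better understood \cite{DK20,WY20,HC26,DD26}. In one dimension, Li and Schmidt \cite{LS17} properly learn the density, and we use their algorithm as a subroutine.

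\paragraph{List Decodable Learning and Resilience.}
List decodable robust statistics was developed in \cite{CSV17}, and resilience was defined in \cite{SCV18}. Anti-concentration and conditioning were used for regression in \cite{KKK19,RY19} and assembled into a general framework in \cite{RY20}. Those works carry out the two steps inside a sum-of-squares relaxation. We can choose our own queries, so we do not need the relaxation. We decode along lines through the conditioned point, as Sudan, Trevisan and Vadhan \cite{STV01} do for Reed--Muller codes.

\paragraph{Identifiability.}
Our univariate argument factors a Wronskian differential operator, following Frobenius and P\'olya \cite{Pol22}. Voorhoeve and van der Poorten \cite{VP75} used Wronskians to count zeros of sums of the kind we study. Liu and Moitra \cite{LM21} used differential operators to remove components from the generating function of a mixture. An analysis by nested clusters of parameters appears in the work of Heinrich and Kahn \cite{HK18} on one-parameter families.

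\section{List Decoding via Projections}\label{sec:framework}

Write $g_j=\cN(\mu_j,\Sigma_j)$. For $v\neq0$, let $M^v$ and $g_j^v$ be the laws of $\iprod{X,v}$ under $M$ and $g_j$. We identify a univariate Gaussian with the pair formed by its mean and variance, so that $g_j^v$ is the point
\[
p_j(v)=\big(\iprod{\mu_j,v},\ v^\top\Sigma_jv\big)\in\R^2 .
\]
Suppose we can compute, for any $v$, a list of $k$ points one of which is close to $p_i(v)$. Then learning $g_i$ is a regression problem in which one label in $k$ is an inlier. This section produces such lists from resilience and then decodes them. Standard facts are collected in Appendix~\ref{app:toolkit}.

\subsection{Resilience}

For Gaussians $g=\cN(\mu,\Sigma)$ and $h=\cN(\mu',\Sigma')$, say that $g$ is \emph{$\eta$-near} $h$ if
\[
\norm{\Sigma'^{-1/2}(\mu-\mu')}\le\eta
\qquad\text{and}\qquad
\norm{\Sigma'^{-1/2}\Sigma\Sigma'^{-1/2}-I}_F\le\eta .
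\]
This relation is not symmetric. It is invariant under invertible affine maps and is inherited by one-dimensional projections. Let $M[h,\eta]$ be the total weight of the components of $M$ that are $\eta$-near $h$.

\begin{definition}[Resilience]
Univariate $k$-mixtures are \emph{$(\gamma,\eta,\delta)$-resilient} if, for any two of them with $\norm{M-M'}_1\le\delta$ and any univariate Gaussian $h$,
\[
M[h,\gamma]\le M'[h,\eta]+\eta .
\]
\end{definition}

Resilience says that any mixture that fits the data has the right components. It therefore turns density estimation into list decoding.

\begin{lemma}\label{lem:oracle}
Suppose that univariate $k$-mixtures are $(0,\eta,\delta)$-resilient and that $\eta\le w/(4k)$. Given $v\ne0$ and samples from $M$, in time $2^{\poly(k)}\poly(1/\delta,\log(1/\beta))$ we can compute a list $\cL(v)$ of at most $k$ univariate Gaussians such that, with probability $1-\beta$:
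\begin{enumerate}
\item[(a)] for every $i$ with $w_i\ge w$, some member of $\cL(v)$ is $\eta$-near $g_i^v$;
\item[(b)] for every $h\in\cL(v)$, some $g_j^v$ is $\eta$-near $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using fresh samples and Fact~\ref{fact:LS}, find a $k$-mixture $M'$ with $\norm{M^v-M'}_1\le\delta$. Let $\cL(v)$ consist of its components of weight at least $w/(2k)$. If $w_i\ge w$, then $M'[g_i^v,\eta]\ge w-\eta\ge w/2$, which gives (a). If $h\in\cL(v)$, then $M^v[h,\eta]\ge w/(2k)-\eta>0$, which gives (b).
\end{proof}

\subsection{Conditioning on an Inlier}

We first decode a component whose parameters are bounded. The other components may be arbitrary. Use the maximum norm on $\R^2$, and put
\[
D=100k\sqrt d,\qquad J=12k^2,\qquad \xi=2\eta D^2,\qquad
\mathcal U=\{e_\ell+e_{\ell'}:1\le\ell\le\ell'\le d\}.
\]

\begin{algorithm}[H]\label{alg:lift}
\caption{Decoding bounded components}
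\KwResult{At most $k$ pairs $(\hat\mu,\hat\Sigma)$.}
Draw $v_0\sim\cN(0,I_d)$. Compute $\cL(v_0)$, and $\cL(v_0+tu)$ for all $u\in\mathcal U$ and $t\in\{1,\dots,2k\}$, with total failure probability at most $1/(2500k^2)$. Discard all members of variance above $2D^2$\;
\ForEach{$y\in\cL(v_0)$}{
For each $u\in\mathcal U$, try all $y_1\in\cL(v_0+u)$ and $y_2\in\cL(v_0+2u)$ to find a pair $\psi=(\psi_1,\psi_2)$ of polynomials of degree at most $2$, taking the values $y,y_1,y_2$ at $0,1,2$, such that $\psi(t)$ is within $2J\xi$ of $\cL(v_0+tu)$ for all $t\in\{0,\dots,2k\}$. If there is none, abandon $y$. Otherwise set $a_u=\psi_1(1)-\psi_1(0)$ and $b_u=\frac12(\psi_2(2)-2\psi_2(1)+\psi_2(0))$\;
Output $\hat\mu_\ell=\frac12a_{2e_\ell}$ and $\hat\Sigma_{\ell\ell'}=\frac12b_{e_\ell+e_{\ell'}}-\frac18b_{2e_\ell}-\frac18b_{2e_{\ell'}}$\;
}
\end{algorithm}

\begin{theorem}\label{thm:lift}
There is an absolute constant $C_1\ge 1$ such that the following holds under the hypotheses of Lemma~\ref{lem:oracle}. Fix $i$ with $w_i\ge w$, $\norm{\mu_i}\le1$ and $\Sigma_i\preceq I$. With probability at least $1-1/(500k^2)$, some output of Algorithm~\ref{alg:lift} satisfies
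\[
\max\big\{\norm{\hat\mu-\mu_i},\ \norm{\hat\Sigma-\Sigma_i}_F\big\}\le C_1d^2k^{12}\eta .
\]
\end{theorem}

\begin{proof}
Let $\nu=c/k^6$ for a small absolute constant $c$. By Markov's inequality and Fact~\ref{fact:CW}, with the stated probability all the lists satisfy Lemma~\ref{lem:oracle}, $\norm{v_0}\le D/2$, and
\begin{equation}\label{eq:anti}
\norm{p_j(v_0)-p_i(v_0)}\ \ge\ \nu\max\big\{\norm{\mu_j-\mu_i},\norm{\Sigma_j-\Sigma_i}_F\big\}
\qquad\text{for all }j.
\end{equation}
Every queried $v$ then has $\norm v\le D$. So after the discarding step, $\cL(v)$ still has a member within $\xi$ of $p_i(v)$, and each of its members is within $\xi$ of some $p_j(v)$.

By Lagrange interpolation, a polynomial of degree at most $2$ that is bounded by $x$ at three distinct integers of $[0,2k]$ is bounded by $Jx$ on all of $[0,2k]$. Both coordinates of $t\mapsto p_j(v_0+tu)$ are such polynomials.

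Condition on an inlier: take $y\in\cL(v_0)$ within $\xi$ of $p_i(v_0)$. Fix $u$. If $y_1,y_2$ are also within $\xi$ of the values of $p_i$, their interpolant is within $J\xi$ of $p_i(v_0+tu)$ on $[0,2k]$ and passes the test. So $y$ is not abandoned.

Now let $\psi$ be any interpolant that passes the test. For each of the $2k+1$ values of $t$, the point $\psi(t)$ is within $3J\xi$ of $p_j(v_0+tu)$ for some $j$. Some $j$ occurs three times, and for this $j$,
\[
\norm{\psi(t)-p_j(v_0+tu)}\le3J^2\xi\qquad\text{for all }t\in[0,2k].
\]
Hence $a_u$ and $b_u$ are within $6J^2\xi$ of $\iprod{\mu_j,u}$ and $u^\top\Sigma_ju$. Taking $t=0$ gives $\norm{p_j(v_0)-p_i(v_0)}\le4J^2\xi$. By \eqref{eq:anti}, the parameters of $g_j$ are within $4J^2\xi/\nu$ of those of $g_i$. As $\norm u\le2$, it follows that $a_u$ and $b_u$ are within $22J^2\xi/\nu=O(dk^{12}\eta)$ of $\iprod{\mu_i,u}$ and $u^\top\Sigma_iu$. The same bound holds for the error in each entry of $\hat\mu$ and $\hat\Sigma$, and the theorem follows.
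\end{proof}

The index $j$ in this proof may depend on $u$ and need not equal $i$. This is why no separation between components is required.

\subsection{List-decoding}

Theorem~\ref{thm:lift} gives additive error, which is enough only if $\Sigma_i$ is well conditioned in the current coordinates. If it is not, we learn a thin slab that contains almost all of $g_i$. Samples from that slab give better coordinates, and each slab eliminates at least one other component. Given $w,\eps\in(0,1/2]$, put
\begin{equation}\label{eq:params}
N=\lceil10^5d^2k^2/w\rceil,\qquad \lambda=N^{-16},\qquad \eta=\frac{\eps\lambda}{C_1d^2k^{12}}\le\frac w{4k}.
\end{equation}

\begin{algorithm}[H]\label{alg:list}
\caption{$\textsc{Decode}(\Omega,t)$, first called with $\Omega=\R^d$ and $t=1$}
\KwResult{A list of Gaussians, shared by all calls.}
Draw $N$ fresh samples from $M$ and let $Y$ be those in $\Omega$. Pick $y_0\in Y$ and set $S=\sum_{y\in Y}(y-y_0)(y-y_0)^\top$. Return if $Y$ is empty or $S$ is singular\;
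Change coordinates affinely so that $y_0=0$ and $S=I$\;
Run Algorithm~\ref{alg:lift} on the whole mixture $M$ in these coordinates\;
\ForEach{output $(\hat\mu,\hat\Sigma)$}{
\uIf{$\hat\Sigma\succ\lambda I$}{add $\cN(\hat\mu,\hat\Sigma)$, mapped back to the original coordinates, to the list\;}
\ElseIf{$t<k$}{find a unit vector $v$ with $v^\top\hat\Sigma v\le\lambda$\;
call $\textsc{Decode}\big(\Omega\cap\{x:|\iprod{x-\hat\mu,v}|\le N^{-4}\},\ t+1\big)$\;}
}
\end{algorithm}

The change of coordinates, the test $\hat\Sigma\succ\lambda I$ and the vector $v$ all come from Cholesky elimination. The next theorem is proved in Appendix~\ref{app:list}.

\begin{theorem}\label{thm:list}
Suppose that univariate $k$-mixtures are $(0,\eta,\delta)$-resilient for the $\eta$ in \eqref{eq:params}. Then Algorithm~\ref{alg:list} runs in time $2^{\poly(k)}\poly\big(d/(w\eps\delta)\big)$ and returns at most $k^k$ Gaussians. With probability at least $0.99$, every component of weight at least $w$ is $\eps$-near one of them.
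\end{theorem}

\section{Resilience of Gaussian Mixtures}

By the previous section, the running time is governed by the resilience of univariate mixtures. In this section we bound it. Theorems~\ref{thm:main} and~\ref{thm:param} are then deduced in Appendices~\ref{app:main} and~\ref{app:param}.

\begin{theorem}[Resilience on the line]\label{thm:resilience}
There is $\Gamma=2^{\poly(k)}$ such that, for every $\eta\in(0,1/2]$, univariate $k$-mixtures are $\big(\eta^2/\Gamma,\ \eta,\ (\eta/\Gamma)^{10k}\big)$-resilient.
\end{theorem}

We work with generating functions. Fix $m\ge2$. A \emph{sum} is an entire function with at most $m$ terms of the form
\[
F(z)=\sum_jc_je^{q_j(z)},\qquad q_j(z)=a_jz+\tfrac12b_jz^2,\qquad a_j,b_j,c_j\in\R .
\]
The \emph{scale} of the $j$th term is $\max\{|a_j|,\sqrt{|b_j|}\}$. Replacing $z$ by $z/t$ divides all scales by $t$. Write $\norm F_R=\max_{|z|\le R}|F(z)|$; in the lemmas below, $\norm F_1$ always has this meaning. The constants $A,A',A'',K$ depend only on $m$ and lie between $2$ and $2^{\poly(m)}$. In particular, they do not depend on the $c_j$ or on how close the $q_j$ are to one another.

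The first two lemmas bound the growth of a sum. They are proved in Appendices~\ref{app:growth} and~\ref{app:zoom}. The second is the source of the exponent $O(k)$.

\begin{lemma}\label{lem:growth}
If all scales are at most $1$ and $R\ge1$, then $\norm F_R\le Ae^{40R^2}\norm F_1$.
\end{lemma}

\begin{lemma}\label{lem:zoom}
If all scales are at most $1$ and $0<\tau\le1$, then $\norm F_1\le A'\tau^{-2m}\norm F_\tau$.
\end{lemma}

The third lemma says that terms of large scale cannot cancel terms of small scale. It is important that the gap $K$ does not depend on $\Lambda$.

\begin{lemma}\label{lem:separate}
There is $K\le 2^{\poly(m)}$ with the following property. Let $\Lambda\ge K$, and suppose that every scale of $F$ lies in $[0,1]\cup[K,\Lambda]$. Let $H$ consist of the terms of scale at most $1$. Then $\norm H_1\le\Lambda^{\poly(m)}\norm F_{1/\Lambda}$.
\end{lemma}

We prove Lemma~\ref{lem:separate} in Section~\ref{sec:separate}, after deducing the theorem.

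\subsection{From Scales to Resilience}

Call $r>0$ a \emph{gap} of $F$ if no scale lies in $(r,Kr)$. There are at most $m$ scales, so for every $\rho>0$ one of $\rho K^{-1},\dots,\rho K^{-m-1}$ is a gap.

\begin{lemma}\label{lem:scales}
Suppose that all scales of $F$ are at most $B$ and that $r\le B$ is a gap. Let $I$ index the terms of scale at most $r$. Then
\[
\Big|\sum_{j\in I}c_j\Big|\le (A'')^m\,(B/r)^{2m}\,\norm F_{1/B}.
\]
\end{lemma}

\begin{proof}
We prove the bound with $(A'')^n$ in place of $(A'')^m$, by induction on the number $n$ of terms outside $I$. If $n=0$, the left side is $|F(0)|$ and the bound is clear.

Otherwise let $\rho>r$ be the largest scale. After rescaling $z$, Lemma~\ref{lem:zoom} gives
\[
\norm F_{1/\rho}\le A'(B/\rho)^{2m}\norm F_{1/B}.
\]
Take a gap among $\rho K^{-1},\dots,\rho K^{-m-1}$, and let $r'$ be the larger of this gap and $r$. Then $r'$ is a gap and $K\le\rho/r'\le K^{m+1}$. Let $H$ consist of the terms of scale at most $r'$. After rescaling, Lemma~\ref{lem:separate} with $\Lambda=\rho/r'$ gives
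\[
\norm H_{1/r'}\le K^{(m+1)\poly(m)}\norm F_{1/\rho}.
\]
The sum $H$ has fewer terms outside $I$, so the induction hypothesis applies to it with $r'$ in place of $B$. Since $(r'/r)(B/\rho)\le B/r$, the claim follows with $A''=A'K^{(m+1)\poly(m)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resilience}]
By affine invariance assume $h=\cN(0,1)$. Let $m=2k$ and $B=\Gamma/\eta$, so that $M$ and $M'$ are at $L^1$ distance at most $B^{-10k}$. Write $M-M'=\sum_jc_j\cN(\mu_j,\sigma_j^2)$, where $\sum_j|c_j|=2$. Multiplying by a Gaussian window and integrating gives
\[
\tilde F(z):=e^{-z^2/4}\int e^{zx-x^2/2}\,(M-M')(x)\,dx=\sum_jc_j\theta_j\,e^{a_jz+b_jz^2/2},
\]
where
\[
a_j=\frac{\mu_j}{1+\sigma_j^2},\qquad
b_j=\frac{\sigma_j^2-1}{2(1+\sigma_j^2)},\qquad
\theta_j=\frac{e^{-\mu_j^2/(2+2\sigma_j^2)}}{\sqrt{1+\sigma_j^2}} .
\]
For $|z|\le1$ we have $|\tilde F(z)|\le3B^{-10k}$. Also $|b_j|\le1/2$ and $\theta_j\le e^{-a_j^2/2}$. So the terms with $|a_j|>B$ contribute at most $7e^{-B^2/2}$ on $|z|\le1/B$, which is at most $7B^{-10k}$ if $\Gamma\ge20k$. Let $F$ consist of the other terms. Its scales are at most $B$, and $\norm F_{1/B}\le10B^{-10k}$.

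Choose a gap $r$ with $\eta K^{-m-1}/10\le r\le\eta/10$, and let $I$ index the terms of scale at most $r$. By Lemma~\ref{lem:scales} and $B/\eta\le B^2$,
\[
\Big|\sum_{j\in I}c_j\theta_j\Big|\le10\,(A'')^m(10K^{m+1})^{2m}B^{-2k}\le\eta/4 ,
\]
provided $\Gamma\ge40(A'')^m(10K^{m+1})^{2m}$. We fix $\Gamma=2^{\poly(k)}$ satisfying both requirements.

The parameters can be read back from
\[
\mu_j=\frac{2a_j}{1-2b_j},\qquad
\sigma_j^2-1=\frac{4b_j}{1-2b_j},\qquad
\sqrt2\,\theta_j=\sqrt{1-2b_j}\;e^{-a_j^2/(1-2b_j)} .
\]
For $j\in I$ we have $|a_j|\le\eta/10$ and $|b_j|\le\eta^2/100$. So that component is $\eta$-near $h$, and $|\sqrt2\theta_j-1|\le\eta/20$. Therefore $|\sum_{j\in I}c_j|\le\sqrt2\eta/4+\eta/10\le\eta$.

Conversely, a component that is $(\eta^2/\Gamma)$-near $h$ has scale at most $\eta/\sqrt\Gamma\le r$, so it belongs to $I$. Thus $M[h,\eta^2/\Gamma]$ is at most the weight of $M$ in $I$. This exceeds the weight of $M'$ in $I$ by at most $\eta$, and the latter weight is at most $M'[h,\eta]$.
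\end{proof}

\subsection{An Annihilating Operator}\label{sec:operator}

Let $q_1,\dots,q_n$ be distinct, with $n\le m$. The functions $e^{q_j}$ are linearly independent, since one of them dominates the others as $z\to+\infty$. Write $\Wr$ for the Wronskian, and define $W_0=1$, $T_0H=H$, and
\[
W_j=e^{-(q_1+\dots+q_j)}\,\Wr(e^{q_1},\dots,e^{q_j}),\qquad
T_jH=\frac{\Wr(e^{q_1},\dots,e^{q_j},H)}{\Wr(e^{q_1},\dots,e^{q_j})}.
\]
Each $W_j$ is a nonzero polynomial of degree at most $j(j-1)/2$. If $H$ is entire, so is $W_j\cdot T_jH$. The operator $T_j$ is monic of order $j$ and annihilates $e^{q_1},\dots,e^{q_j}$. These properties determine it, and $T_{j-1}e^{q_j}=e^{q_j}W_j/W_{j-1}$. Hence
\begin{equation}\label{eq:factor}
T_j=\Big(\frac d{dz}-r_j\Big)T_{j-1},\qquad
r_j=q_j'+\frac{W_j'}{W_j}-\frac{W_{j-1}'}{W_{j-1}} .
\end{equation}

Let $Z$ be the set of zeros of the $W_j$ and of the nonconstant $q_j'$, so that $|Z|\le m^3$. At any point at distance at least $s$ from $Z$,
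\begin{equation}\label{eq:r}
|r_j-q_j'|\le m^2/s .
\end{equation}
Only the degrees of the $W_j$ enter this bound. This is what makes our estimates uniform when the $q_j$ nearly coincide.

\begin{lemma}\label{lem:cauchy}
Let $U$ be the closed disc of radius $s$ about $z_0$, and suppose that $U$ is at distance at least $s$ from $Z$. Let $Q_j=\max_U|q_j'|$ and $\Theta=2m^2/s$. For every entire $H$ and $j\le n$,
\begin{align}
|T_jH(z_0)|&\le\prod_{\ell\le j}(Q_\ell+\Theta)\cdot\max_U|H|,\label{eq:upper}\\
\Big|T_jH(z_0)-H(z_0)\prod_{\ell\le j}\big(-q_\ell'(z_0)\big)\Big|
&\le\Big(\prod_{\ell\le j}(Q_\ell+\Theta)-\prod_{\ell\le j}Q_\ell\Big)\max_U|H| .\label{eq:approx}
\end{align}
\end{lemma}

\begin{proof}
Let $U_j$ be the disc of radius $s(1-j/m)$ about $z_0$. By \eqref{eq:factor}, \eqref{eq:r} and Cauchy's estimate,
\[
\max_{U_j}\big|T_jH+q_j'\,T_{j-1}H\big|\le\Big(\frac ms+\frac{m^2}s\Big)\max_{U_{j-1}}|T_{j-1}H|\le\Theta\max_{U_{j-1}}|T_{j-1}H| .
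\]
Both bounds follow by induction on $j$, at every point of $U_j$.
\end{proof}

Put $\kappa=1/(100m^3)$ and $\Theta_0=2m^2/\kappa$. Call a radius $\rho$ \emph{clear} if the circle $|z|=\rho$ is at distance at least $2\kappa\rho$ from $Z$. Every interval $[t,2t]$ contains a clear radius, because each point of $Z$ excludes a subinterval of length at most $8\kappa t$. On a clear circle, Lemma~\ref{lem:cauchy} applies with $s=\kappa\rho$ and $\Theta=\Theta_0/\rho$.

\subsection{Separating Scales}\label{sec:separate}

\begin{proof}[Proof of Lemma~\ref{lem:separate}]
Let $A_*=Ae^{40\cdot 81}$, so that $\norm H_9\le A_*\norm H_1$ by Lemma~\ref{lem:growth}. Set
\[
K=2m\Theta_0A_*(20/\kappa)^m .
\]
We may assume that $H\ne0$ and that $F$ has a term of scale at least $K$. Let $q_1,\dots,q_n$ be the distinct exponents of such terms, and use the notation of Section~\ref{sec:operator} for them. Put $\omega_j=\max\{|a_j|,|b_j|\}\ge K$ and $\Pi=\prod_j\omega_j$. Consider the entire function
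\[
G=W_n\cdot T_nF=W_n\cdot T_nH .
\]
We bound $G$ on three circles.

\emph{A lower bound at radius $2$.} Take a clear radius in $[1,2]$, and let $z_0$ maximize $|H|$ on that circle. Then $|H(z_0)|\ge\norm H_1$. We claim that $|q_j'(z_0)|\ge\kappa\omega_j/2$. If $|a_j|\ge4|b_j|$, then $|a_j+b_jz_0|\ge|a_j|/2$. Otherwise $|b_j|\ge\omega_j/4$, and the zero of $q_j'$ is at distance at least $2\kappa$ from $z_0$. This proves the claim.

Apply \eqref{eq:approx} with $Q_j\le10\omega_j$ and $\Theta\le\Theta_0$. Its right side is increasing in these quantities, so it is at most
\[
10^n\,\Pi\Big(\big(1+\tfrac{\Theta_0}{10K}\big)^n-1\Big)A_*\norm H_1
\le10^n\,\Pi\,\frac{m\Theta_0A_*}K\norm H_1
\le\tfrac12(\kappa/2)^n\,\Pi\,\norm H_1 .
\]
The main term in \eqref{eq:approx} has modulus at least $(\kappa/2)^n\Pi\norm H_1$. Therefore
\begin{equation}\label{eq:G2}
\norm G_2\ge\tfrac12(\kappa/2)^n\,\Pi\,|W_n(z_0)|\,\norm H_1>0 .
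\end{equation}

\emph{An upper bound at radius $4$.} For $|z|\le8$ and any zero $\zeta$ of $W_n$, we have $|z-\zeta|/|z_0-\zeta|\le1+10/(2\kappa)\le6/\kappa$. Hence
\begin{equation}\label{eq:W}
|W_n(z)|\le(6/\kappa)^{m^2}|W_n(z_0)|\qquad\text{for }|z|\le8 .
\end{equation}
On a clear circle with radius in $[4,8]$ we have $Q_j+\Theta\le11\omega_j$. So \eqref{eq:upper} gives
\[
\norm G_4\le(6/\kappa)^{m^2}\,11^n\,\Pi\,A_*\,|W_n(z_0)|\,\norm H_1 .
\]
Comparing with \eqref{eq:G2}, we get $\norm G_4\le2^L\norm G_2$ for some $L=\poly(m)$ that depends only on $m$. By Hadamard's three circles theorem, $\log\norm G_t$ is convex in $\log t$. Consequently
\begin{equation}\label{eq:hadamard}
\norm G_t\ge(t/2)^L\norm G_2\qquad\text{for }0<t\le2 .
\end{equation}

\emph{An upper bound at a small radius.} Take a clear radius $t\in[1/(4\Lambda),1/(2\Lambda)]$. The discs $U$ about points of this circle lie in $|z|\le1/\Lambda$. On them $Q_j\le2\Lambda$, and $\Theta\le4\Theta_0\Lambda$. Applying \eqref{eq:upper} to $F$ and using \eqref{eq:W},
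\[
\norm G_t\le(6/\kappa)^{m^2}(6\Theta_0\Lambda)^n\,|W_n(z_0)|\,\norm F_{1/\Lambda}.
\]
Combine this with \eqref{eq:hadamard} and \eqref{eq:G2}, cancel $|W_n(z_0)|$, and use $\Pi\ge1$:
\[
\norm H_1\le2(2/\kappa)^m(8\Lambda)^L(6/\kappa)^{m^2}(6\Theta_0\Lambda)^m\norm F_{1/\Lambda}
\le\Lambda^{\poly(m)}\norm F_{1/\Lambda}. \qedhere
\]
\end{proof}

\appendix

\section{Toolkit}\label{app:toolkit}

\begin{fact}[Hypothesis selection \cite{DL01,DK14}]\label{fact:select}
Suppose we have samples from a density $f$, and $n$ candidate densities that can be sampled and evaluated. Using $\poly(n,1/\eps,\log(1/\beta))$ samples, evaluations and time, we can find with probability $1-\beta$ a candidate within total variation distance $O(\mathrm{opt}+\eps)$ of $f$. Here $\mathrm{opt}$ is the distance from $f$ to the closest candidate.
\end{fact}

\begin{fact}[Proper learning on the line \cite{LS17}]\label{fact:LS}
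Given $\tilde O(k/\delta^2)$ samples from an arbitrary univariate $k$-mixture, one can find with high probability a $k$-mixture within $L^1$ distance $\delta$ of it, in time $(k\log(1/\delta))^{O(k^4)}+\tilde O(k/\delta^2)$.
\end{fact}

Since $(\ln x)^a\le a^ax$ for $a,x\ge1$, this time is $2^{\poly(k)}\poly(1/\delta)$. Repetition and Fact~\ref{fact:select} reduce the failure probability to $\beta$ at the cost of a factor $\poly(\log(1/\beta))$.

\begin{fact}[Anti-concentration \cite{CW01}]\label{fact:CW}
There is an absolute constant $C$ such that, for $v\sim\cN(0,I_d)$, every polynomial $P$ of degree at most $2$ and every $\nu>0$,
\[
\Pr\big[\,|P(v)|<\nu\,(\E P(v)^2)^{1/2}\,\big]\le C\sqrt\nu .
\]
\end{fact}

We apply this with $\E\iprod{a,v}^2=\norm a^2$ and with $\E(v^\top Xv)^2\ge\norm X_F^2$ for symmetric $X$.

\begin{fact}[Zeros \cite{KMV10}]\label{fact:sturm}
A nonzero real linear combination of at most $m$ univariate Gaussian densities with distinct variances has at most $2m-2$ real zeros.
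\end{fact}

A finite pattern of strict signs survives a small perturbation of the variances. So the combination has at most $2m-2$ sign changes even if some variances are equal.

\begin{fact}\label{fact:tv}
If $g$ is $\eta$-near $h$ and $\eta\le1/2$, then $\dtv(g,h)\le\eta$.
\end{fact}

Indeed, $x-1-\ln x\le(x-1)^2$ for $x\ge1/2$. So the relative entropy of $g$ with respect to $h$ is at most $\eta^2$, and Pinsker's inequality applies.

\section{Omitted Proofs}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

Run Algorithm~\ref{alg:list} with $w=\eps/k$. By Theorem~\ref{thm:resilience} we may take $\delta=(\eta/\Gamma)^{10k}$ in Theorem~\ref{thm:list}, where $1/\eta=\poly(dk/\eps)$. So the time is $2^{\poly(k)}(d/\eps)^{O(k)}$.

Form all mixtures of $k$ members of the list, with repetition allowed, whose weights are multiples of $1/\lceil k/\eps\rceil$. There are at most $k^{k^2}(3k/\eps)^k$ of them. With probability $0.99$, one is within total variation distance $3\eps$ of $M$. To see this, move the weight of all components lighter than $w$ to the heaviest component, replace each remaining component by a list member that it is $\eps$-near, and round the weights. Each step costs at most $\eps$, the second by Fact~\ref{fact:tv}. Fact~\ref{fact:select} now selects a mixture within $O(\eps)$ of $M$. Dividing $\eps$ by a constant finishes the proof. \qed

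\subsection{Proof of Theorem~\ref{thm:param}}\label{app:param}

We compute a very accurate list and then estimate the weight of each member. With $c$ a small absolute constant, put
\[
\nu'=ck^{-2k-2},\qquad D'=100k^kd,\qquad
\eta_1=\frac{\eps\nu'}{20D'},\qquad\eta_2=\frac{\eta_1^2}\Gamma,\qquad\eta_3=\frac{\eta_2^2}\Gamma .
\]
Run Algorithm~\ref{alg:list} with $w=\eps$ and accuracy $\eta_3$. For each list member $\hat g$, change coordinates so that $\hat g=\cN(0,I)$, and draw $v\sim\cN(0,I)$. Use Fact~\ref{fact:LS} to fit a $k$-mixture $M'$ to $M^v$ within $L^1$ distance $(\eta_2/\Gamma)^{10k}$, and set
\[
\hat w(\hat g)=M'[\hat g^v,\eta_2].
\]
Since $1/\eta_3=2^{\poly(k)}\poly(d/\eps)$, all this takes time $2^{\poly(k)}(d/\eps)^{O(k)}$.

The list has at most $k^k$ members. By Markov's inequality and Fact~\ref{fact:CW}, with probability at least $0.95$ the list is correct, all the fits succeed, and for every $\hat g$ and $j$ we have $\norm v^2\le D'$ and
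\[
\max\big\{|\iprod{\mu_j,v}|,\ |v^\top(\Sigma_j-I)v|\big\}\ge\nu'\max\big\{\norm{\mu_j},\norm{\Sigma_j-I}_F\big\}
\]
in the coordinates of $\hat g$. So if $g_j^v$ is $\eta_1$-near $\hat g^v$, then $g_j$ is $(\eps/20)$-near $\hat g$. By Fact~\ref{fact:tv} and the separation assumption, this happens for at most one $j$.

Theorem~\ref{thm:resilience} gives $\hat w(\hat g)\le M^v[\hat g^v,\eta_1]+\eta_1$. Keep only the members with $\hat w(\hat g)>\eta_1$. Each of them is within total variation distance $\eps/20$ of a unique $g_j$, and satisfies $\hat w(\hat g)\le w_j+\eta_1$. Conversely, each $g_j$ is $\eta_3$-near some member $\hat g$. For that member, Theorem~\ref{thm:resilience} gives $\hat w(\hat g)\ge w_j-\eta_2$, so it is kept.

Two kept members are within distance $\eps/10$ if they belong to the same $g_j$, and at distance at least $9\eps/10$ otherwise. Estimate these distances by sampling, with total failure probability $0.01$, and group the members accordingly. From each group output the member with the largest $\hat w$, together with that value. \qed

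\subsection{Proof of Theorem~\ref{thm:list}}\label{app:list}

The recursion has depth at most $k$, and each call handles at most $k$ outputs. With Lemma~\ref{lem:oracle}, this gives the bounds on the list size and the running time.

Fix $i$ with $w_i\ge w$. Say that $g_j$ is \emph{dead} in $\Omega$ if $g_j(\Omega)\le N^{-2}$. Say that $(\Omega,t)$ is \emph{good} if $g_i(\Omega)\ge1-3(t-1)N^{-8}$ and at least $t-1$ components are dead in $\Omega$. The first call is good. We show that, with probability at least $1-1/(100k^2)$, a good call has an output for which one of two things holds. Either the output is added to the list and $g_i$ is $\eps$-near it, or it defines a region $\Omega'$ such that $(\Omega',t+1)$ is good. The second case is impossible for $t=k$, because $g_i$ is not dead. A union bound over at most $k$ calls for each of at most $k$ indices $i$ then proves the theorem.

Consider a good call, and condition on everything before it. Write each of its $N$ draws as $\mu_j+\Sigma_j^{1/2}z$, where $j$ is its component and $z\sim\cN(0,I_d)$. Except with probability $1/(1000k^2)$, the following hold.
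\begin{enumerate}
\item[(i)] The sum of $(1,z)(1,z)^\top$ over the draws from $g_i$ is at least $I_{d+1}$.
\item[(ii)] Every draw has $\norm z\le N$.
\item[(iii)] Every draw from $g_i$ lies in $\Omega$, and no draw from a dead component does.
\end{enumerate}
For (i), the sum has mean $Nw_iI$, and its expected squared Frobenius deviation is at most $3(d+1)^2Nw_i$. By Chebyshev's inequality it is at least $Nw_iI/2$, except with probability $12(d+1)^2/(Nw_i)\le1/(2000k^2)$. Item (ii) fails with probability at most $d/N$, by Markov's inequality. Item (iii) fails with probability at most $3kN^{-7}+1/N$.

By (i) and (iii), every vector $v$ satisfies
\[
v^\top Sv\ge\iprod{\mu_i-y_0,v}^2+v^\top\Sigma_iv .
\]
So $S$ is nonsingular, and in the new coordinates $\norm{\mu_i}\le1$ and $\Sigma_i\preceq I$. By Theorem~\ref{thm:lift}, except with probability $1/(500k^2)$, some output has
\[
\norm{\hat\mu-\mu_i}\le\eps\lambda,\qquad\norm{\hat\Sigma-\Sigma_i}_F\le\eps\lambda .
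\]
If $\hat\Sigma\succ\lambda I$, then $g_i$ is $\eps$-near $\cN(\hat\mu,\hat\Sigma)$, and we are in the first case.

Otherwise let $v$ be the unit vector found, and let $\Omega'$ be the intersection of $\Omega$ with the slab $|\iprod{x-\hat\mu,v}|\le N^{-4}$. Under $g_i$, the second moment of $\iprod{x-\hat\mu,v}$ is at most $3\lambda$. So $g_i$ puts mass at most $3\lambda N^8=3N^{-8}$ outside the slab.

It remains to find a newly dead component. In the new coordinates $y_0=0$ and $\sum_{y\in Y}\iprod{y,v}^2=1$. So two points of $Y$ have projections at least $N^{-1/2}$ apart, and one of them, $y$, has $|\iprod{y-\hat\mu,v}|\ge N^{-1/2}/2$. Let $g_j$ be the component of $y$, which by (iii) is not dead in $\Omega$. Let $\sigma^2=v^\top\Sigma_jv$.

If $\sigma\ge N^{-3/2}/4$, the slab has $g_j$-mass at most $N^{-4}/\sigma\le4N^{-5/2}$. If $\sigma<N^{-3/2}/4$, then (ii) gives $|\iprod{\mu_j-\hat\mu,v}|\ge N^{-1/2}/4$, so the slab is at distance at least $N^{-1/2}/8$ from $\mu_j$. A univariate Gaussian density is at most $1/(4x)$ at distance $x$ from its mean, so the slab has $g_j$-mass at most $4N^{-7/2}$. In both cases $g_j$ is dead in $\Omega'$. Hence $(\Omega',t+1)$ is good. \qed

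\subsection{Proof of Lemma~\ref{lem:growth}}\label{app:growth}

Merge equal exponents, and use the notation of Section~\ref{sec:operator} for all $n\le m$ exponents of $F$. Then $T_nF=0$. By \eqref{eq:factor}, the vector $y=(T_0F,\dots,T_{n-1}F)$ satisfies
\[
(T_{j-1}F)'=r_j\,T_{j-1}F+T_jF\qquad(1\le j\le n).
\]

Choose an angle $\phi$ such that the ray $\{te^{i\phi}:t\ge1/2\}$ is at distance at least $2\kappa$ from $Z$. This is possible, because points of $Z$ of modulus below $1/4$ exclude no angle, and every other point excludes a set of angles of measure at most $8\pi\kappa$. At $z_1=e^{i\phi}/2$, the bound \eqref{eq:upper} with $s=\kappa$ gives $\norm{y(z_1)}_\infty\le(2+\Theta_0)^m\norm F_1$.

Take a clear radius in $[R,2R]$. Any point of that circle can be reached from $z_1$ by following the ray and then the circle. This path has length at most $9R$, lies in $|z|\le2R$, and stays at distance at least $2\kappa$ from $Z$. By \eqref{eq:r}, along the path
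\[
\norm{y'}_\infty\le(2+2R+m^2/\kappa)\norm y_\infty .
\]
Gr\"onwall's inequality and the maximum principle now give
\[
\norm F_R\le(2+\Theta_0)^m\exp\big(9R(2+2R+m^2/\kappa)\big)\norm F_1 .
\]
The exponent is at most $37R^2+21m^4/\kappa^2$, which proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:zoom}}\label{app:zoom}

Assume $F\ne0$. Let $V=82$, and let $f$ be the real function $\sum_jc_j\,\cN(a_j,b_j+V)$. Then
\begin{equation}\label{eq:mgf}
\int e^{zx}f(x)\,dx=F(z)\,e^{Vz^2/2}.
\end{equation}

\emph{Tails.} Apply Fourier inversion to $e^{tx}f(x)$ for $t=\pm2$. By Lemma~\ref{lem:growth},
\[
e^{tx}|f(x)|\le\frac1{2\pi}\int|F(t+i\zeta)|\,e^{V(4-\zeta^2)/2}\,d\zeta\le Ae^{160+2V}\norm F_1 .
\]
Thus $|f(x)|\le A_1e^{-2|x|}\norm F_1$, where $A_1=Ae^{160+2V}$.

\emph{Sign changes.} By Fact~\ref{fact:sturm}, $f$ changes sign at points $x_1,\dots,x_\ell$ with $\ell\le2m-2$. Choose the sign of
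\[
P(x)=\pm\prod_{j\le\ell}\frac{x-x_j}{1+|x_j|}
\]
so that $Pf\ge0$. The absolute values of the coefficients of $P$ sum to at most $1$. By \eqref{eq:mgf} and Cauchy's estimate on $|z|=\tau$,
\begin{equation}\label{eq:Pf}
\int|P||f|=\int Pf\le\max_{j\le2m-2}\Big|\int x^jf(x)\,dx\Big|\le(2m)!\,e^{V/2}\tau^{-2m}\norm F_\tau .
\end{equation}

\emph{Combining the bounds.} Put $A_2=e^{V/2}A_1$, $s=1/(16mA_2)$ and $X=\ln(8A_2)$. Let $E$ be the set of $x\in[-X,X]$ at distance at least $s$ from every $x_j$. On $E$, each factor of $P$ has modulus at least $s/(2+X)$. By \eqref{eq:mgf} and the tail bound,
\[
\norm F_1\le e^{V/2}\int e^{|x|}|f(x)|\,dx
\le e^{V/2+X}\Big(\frac{2+X}s\Big)^{2m}\int|P||f|\;+\;A_2\big(4ms+2e^{-X}\big)\norm F_1 .
\]
The last term equals $\frac12\norm F_1$. Move it to the left side and apply \eqref{eq:Pf}. Since $A_2\le2^{\poly(m)}$, the resulting constant $A'$ is at most $2^{\poly(m)}$. \qed

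\end{document}
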